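\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\p}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\k}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\title[Property (T) and Howe--Moore for birational groups]{Property (T) and the Howe--Moore theorem for groups of birational transformations}
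\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety over a local field. We show that $\Bir(X)$, with its Euclidean topology, shares several rigidity properties of semisimple groups, the rulings of $X$ playing the role of root subgroups. Every Cremona group of rank at least two has Kazhdan's property~(T). In characteristic zero and for every $X$, we prove a Howe--Moore theorem in bounded degree, and we show that injective continuous homomorphisms from $\Bir(X)$ to Hausdorff groups are closed embeddings in bounded degree. All sets of bounded degree are relatively compact exactly when $X$ is not ruled. Nevertheless, the real and complex Cremona groups of rank at least two are not Lie groups modelled on any locally convex space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\k$ be a local field and $X$ a geometrically integral projective variety over $\k$. The group $\Bir(X)$ is a Hausdorff topological group for the Euclidean topology. This topology was constructed for $X=\p^n_\k$ by Blanc and Furter \cite{BF13}, in answer to a question of Serre, and in general by Schaffler \cite{Sch26}. For $n\geq2$, the Cremona group $\Bir(\p^n_\k)$ is topologically simple \cite[Theorem 2]{BZ18}. With Hilbert's fifth problem in mind, Bergner and Zimmermann compared it with a Lie group near the identity: over $\R$ or $\C$, no sequence of non-trivial subgroups converges to the identity \cite{BeZ21}.

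Here we make the comparison at infinity. The rigidity of a semisimple group over $\k$ is expressed by the theorems of Kazhdan and of Howe and Moore, and by the closedness of its homomorphic images. We prove versions of all three for groups of birational transformations in any dimension.

A \emph{ruling} of $X$ is a presentation $\k(X)=K(s)$, where $\k\subset K$ and $s$ is transcendental over $K$. Equivalently, it is a birational map $X\dashrightarrow Z\times\p^1$, and we call $Z$, or $K=\k(Z)$, its \emph{base}. We say that $X$ is \emph{ruled} if it has a ruling. A ruling gives a subgroup $\PSL_2(K)\subset\Bir(X)$, which contains the translations
\[
T^s_\lambda\colon (z,s)\mapsto(z,s+\lambda(z)),\qquad\lambda\in K.
\]
Let $\Bir(X)^+$ be the closure of the subgroup generated by the groups $\PSL_2(K)$ of all rulings. It is normal, so $\Bir(\p^n_\k)^+=\Bir(\p^n_\k)$ for $n\geq2$.

All unitary representations are assumed strongly continuous. A topological group has \emph{property~(T)} if there are a compact subset $Q$ and $\varepsilon>0$ with the following property: any unitary representation $\pi$ with a unit vector $\xi$ such that $\sup_{g\in Q}\|\pi(g)\xi-\xi\|<\varepsilon$ has a non-zero invariant vector.

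\begin{theorem}\label{thm:T}
Let $\k$ be any local field. If $X$ is birational to a product $Y\times\p^2$, then $\Bir(X)^+$ has property~(T). In particular, $\Bir(\p^n_\k)$ has property~(T) for all $n\geq2$.
\end{theorem}

The statement is not vacuous, since $\Bir(X)$ has a faithful unitary representation (Example~\ref{ex:densities}). Locally compact groups with property~(T) are compactly generated, whereas $\Bir(\p^n_\k)$ is not when $n\geq3$ \cite[Proposition 2.6]{BeZ21}. The topology is essential: the action on hypersurfaces studied in \cite{CC19} gives an isometric action of the abstract group $\Bir(\p^n_\C)$, $n\geq2$, on a Hilbert space without fixed point. The closest earlier fixed point theorem that we know is Cornulier's, for actions of $\Bir(\p^2_\C)$ on trees \cite[Appendix]{CL13}.

A function $\varphi$ on $\Bir(X)$ \emph{vanishes at infinity in bounded degree} if, for every set $B$ of bounded degree (Definition~\ref{def:bounded}) and every $\varepsilon>0$, the set $\{f\in B\mid|\varphi(f)|\geq\varepsilon\}$ is relatively compact. The next result is the analogue of the theorem of Howe and Moore \cite{HM79}, and it holds for every variety.

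\begin{theorem}\label{thm:HM}
Let $\k$ be a local field of characteristic zero and $\pi$ a unitary representation of $\Bir(X)$. The following are equivalent.
\begin{enumerate}
\item All coefficients $f\mapsto\langle\pi(f)\xi,\eta\rangle$ vanish at infinity in bounded degree.
\item There is no ruling $\k(X)=K(s)$ such that $\PSL_2(K)$ fixes a non-zero vector.
\end{enumerate}
\end{theorem}

If the base of the ruling is itself ruled, then a vector fixed by $\PSL_2(K)$ is fixed by $\Bir(X)^+$ (Proposition~\ref{prop:mautner}). This leads to the following.

\begin{corollary}\label{cor:HM}
Let $\k$ be a local field of characteristic zero and $\pi$ a unitary representation of $\Bir(X)$ with no non-zero $\Bir(X)^+$-invariant vector.
\begin{enumerate}
\item If $X=\p^2_\k$, or $X=\p^3_\R$, or $\k=\C$ and $\dim X\leq3$, then the coefficients of $\pi$ vanish at infinity in bounded degree.
\item If $X=X'\times\p^1$, the same holds for the restriction of $\pi$ to $\Bir(X')$.
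\end{enumerate}
\end{corollary}

For the remaining Cremona groups we obtain the conclusion of (1) only under the assumption that every $Z$ with $Z\times\p^1$ birational to $\p^n_\k$ is ruled. We do not know whether this always holds, see Question~\ref{q:cancel}.

The third result corresponds to the closed image theorem for semisimple groups \cite{Om66,BG17}.

\begin{theorem}\label{thm:closed}
Let $\k$ be a local field of characteristic zero, and let $\rho$ be an injective continuous homomorphism from $\Bir(X)$ to a Hausdorff topological group. If $B\subset\Bir(X)$ has bounded degree, then $\rho\colon B\to\rho(B)$ is a homeomorphism. If moreover $B$ is closed, then so is $\rho(B)$.
\end{theorem}

Thus any Hausdorff group topology on $\Bir(X)$ for which algebraic families are continuous agrees with the Euclidean topology in bounded degree.

For semisimple groups, such statements come from the Cartan decomposition, which shows that a divergent sequence contracts a unipotent subgroup. We take the way of exploiting a contraction from \cite{HM79,BG17}. No Cartan decomposition is available in $\Bir(X)$, and our main geometric result replaces it.

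\begin{theorem}\label{thm:contraction}
Let $\k$ be a local field of characteristic zero. Let $(f_i)_{i\in I}$ be a family of bounded degree in $\Bir(X)$, and $\omega$ an ultrafilter on $I$ along which it does not converge. Then there are rulings $\k(X)=K(y)=K'(s)$ and elements $\lambda_i\in K$ such that, for all but finitely many $a\in\k$,
\[
\lim_\omega T^y_{a\lambda_i}=\id\qquad\text{and}\qquad\lim_\omega f_i^{-1}\circ T^y_{a\lambda_i}\circ f_i=T^s_a.
\]
\end{theorem}

\begin{corollary}\label{cor:compact}
In characteristic zero, all subsets of $\Bir(X)$ of bounded degree are relatively compact if and only if $X$ is not ruled over $\k$.
\end{corollary}

This parallels the fact that a reductive group over $\k$ is compact exactly when it is anisotropic \cite{Pr82}. That degenerations of birational maps force ruledness is an idea going back to Abhyankar and to Matsusaka and Mumford \cite{MM64}. The new point of Theorem~\ref{thm:contraction} is the contraction.

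Finally, the Lie group structure suggested by Hilbert's fifth problem does not exist, even in infinite dimension.

\begin{proposition}\label{prop:Lie}
Let $\k=\R$ or $\k=\C$ and $n\geq2$. The topological group $\Bir(\p^n_\k)$ has no structure of Lie group modelled on a locally convex space.
\end{proposition}

\section{The Euclidean topology on \texorpdfstring{$\Bir(X)$}{Bir(X)}}\label{sec:topology}

In this section and the next, $\k$ is any local field. We write $F=\k(X)$, $n=\dim X$, and $f^*\phi=\phi\circ f$ for $\phi\in F$ and $f\in\Bir(X)$.

\subsection{Morphisms and bounded degree}

\begin{definition}
Let $A$ be a $\k$-variety, possibly reducible. Consider an isomorphism over $A$ between two dense open subsets of $A\times X$ that both surject onto $A$. The induced map $A(\k)\to\Bir(X)$, $a\mapsto f_a$, is called a \emph{morphism}. The \emph{Euclidean topology} is the finest topology on $\Bir(X)$ for which all morphisms are continuous, where $A(\k)$ carries the topology coming from $\k$.
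\end{definition}

These notions depend only on $F$. By \cite[Theorem A]{Sch26}, $\Bir(X)$ is a Hausdorff topological group. For $\p^n_\k$ one recovers the topology of \cite[Theorem 3]{BF13}. Since a topological group is regular, a subset is relatively compact if and only if every ultrafilter on it converges in the group.

\begin{definition}\label{def:bounded}
A subset of $F$ is \emph{bounded} if it lies in $\{p/q\mid p,q\in V,\ q\neq0\}$ for some finite-dimensional $\k$-subspace $V\subset F$. A subset $B\subset\Bir(X)$ has \emph{bounded degree} if $\{f^*\phi\mid f\in B\cup B^{-1}\}$ is bounded for every $\phi\in F$.
\end{definition}

Bounded sets are stable under the field operations. So it is enough to test generators of $F$, and products of sets of bounded degree have bounded degree. For $\p^n_\k$, the inequality $\deg(f^{-1})\leq\deg(f)^{n-1}$ shows that the sets of bounded degree are the subsets of the closed sets $\Bir(\p^n_\k)_{\leq d}$ of maps of degree at most $d$.

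\begin{example}\label{ex:densities}
Choose a finite extension $\k'$ of $\k$ over which $X$ has a smooth point. The smooth $\k'$-points form an analytic manifold, in which proper subvarieties have measure zero. Hence $\Bir(X)$ acts unitarily on the Hilbert space of its square-integrable half-densities. This action $\kappa$ is faithful, because any $f\neq\id$ moves some small ball off itself.

It is also continuous. Take a morphism $a\mapsto f_a$, a sequence $a_m\to a$, and a continuous half-density $\xi$ with compact support. Then $f_{a_m}^*\xi\to f_a^*\xi$ almost everywhere. All these vectors have the same norm, so they converge in norm.
\end{example}

\subsection{Limits and valuations}

Fix an ultrafilter $\omega$ on a set $I$, and let $\k_\omega=\k^I/\omega$ be the ultrapower of $\k$. Every element of $\k_\omega$ has a limit in the compact space $\p^1(\k)$. The elements with finite limit therefore form a valuation ring $\cO\supset\k$. Its maximal ideal $\mathfrak m$ consists of the elements with limit zero, and $\cO/\mathfrak m=\k$. We denote the valuation by $v$ and write it additively. It need not have rank one.

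Let $F_\omega\subset F^I/\omega$ be the field of classes of bounded families. For $V\subset F$ of finite dimension we have $V^I/\omega=\k_\omega\otimes_\k V$, so $F_\omega$ is the fraction field of $\k_\omega\otimes_\k F$. We define $K_\omega\subset F_\omega$ in the same way for a subfield $\k\subset K\subset F$. Extend $v$ to $F_\omega$ by
\[
v\Big(\sum c_j\otimes e_j\Big)=\min_j v(c_j)\qquad(e_j\in F\text{ linearly independent over }\k).
\]
This is a valuation, because $(\cO\otimes F)/(\mathfrak m\otimes F)=F$ is a domain. Let $R$ be its valuation ring and $R\to F$, $\phi\mapsto\bar\phi$, the residue map. If $x_1,\dots,x_N$ generate the field $F$ over $\k$, then
\begin{equation}\label{eq:R}
R=\{p/p_0\mid p,p_0\in\cO[x_1,\dots,x_N],\ \bar p_0\neq0\}\qquad\text{and}\qquad F_\omega^*=\k_\omega^*\cdot R^*.
\end{equation}

A family $(f_i)_{i\in I}$ of bounded degree induces a $\k_\omega$-automorphism $\sigma$ of $F_\omega$, given by $(\phi_i)\mapsto(f_i^*\phi_i)$.

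\begin{lemma}\label{lem:limit}
Let $(f_i)$, $\sigma$ and $x_1,\dots,x_N$ be as above.
\begin{enumerate}
\item Let $f\in\Bir(X)$. If each $\sigma x_j$ lies in $R$ and has residue $f^*x_j$, then $\lim_\omega f_i=f$.
\item If $v\circ\sigma=v$, then $(f_i)$ converges along $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:R}, $\sigma$ preserves $v$ and induces $f^*$ on the residue field. Hence $\sigma^{-1}$ induces $(f^{-1})^*$. By \eqref{eq:R} again, there is $d$ such that for $\omega$-almost all $i$,
\[
f_i^*x_j=p_{i,j}(x)/p_{i,0}(x),\qquad(f_i^{-1})^*x_j=q_{i,j}(x)/q_{i,0}(x),
\]
where the $p_{i,j}$ and $q_{i,j}$ are polynomials of degree at most $d$ that converge along $\omega$ to polynomials representing $f$ and $f^{-1}$ in the same way.

Put $X_0=\Spec\k[x_1,\dots,x_N]$. Consider the affine space of pairs $(p,q)$ of $(N+1)$-tuples of polynomials of degree at most $d$. It is an open condition that none of $p_0$, $q_0$, $p_0^d\,q_0(p/p_0)$ and $q_0^d\,p_0(q/q_0)$ vanishes identically on $X_0$. On this open set, clearing denominators shows that it is a closed condition that $p/p_0$ and $q/q_0$ map $X_0$ to itself and are inverse to each other. Let $A$ be the resulting variety.

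The tautological maps are inverse isomorphisms between the open subsets $\{p_0\neq0,\ q_0(p/p_0)\neq0\}$ and $\{q_0\neq0,\ p_0(q/q_0)\neq0\}$ of $A\times X_0$, and both sets surject onto $A$. So they define a morphism $A(\k)\to\Bir(X)$. The claim follows from its continuity.

(2) The automorphism $\sigma$ induces a $\k$-automorphism $f^*$ of the residue field, and (1) applies.
\end{proof}

\section{Fixed points and property (T)}

\subsection{Points fixed by translations}

Let $G=\Bir(X)^+$ act by isometries on a metric space, with continuous orbit maps. Fix a point $p$, and let $S\subset G$ be its stabiliser. The function $\ell(g)=d(gp,p)$ is continuous, vanishes exactly on $S$, and satisfies
\begin{equation}\label{eq:ell}
\ell(hgh')=\ell(g)\qquad\text{for }h,h'\in S.
\end{equation}

\begin{proposition}\label{prop:mautner}
Let $F=K(s)$ be a ruling whose base is ruled. If $T^s_a\in S$ for all $a\in\k$, then $S=G$.
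\end{proposition}

We first recall the classical argument of Mautner, see \cite[Section 1.4]{BHV08}.

\begin{lemma}\label{lem:SL2}
\begin{enumerate}
\item If a continuous homomorphism $\SL_2(\k)\to G$ sends the upper unipotent matrices into $S$, then its image lies in $S$.
\item If $F=K(s)$ is any ruling and $T^s_a\in S$ for all $a\in\k$, then $\PSL_2(K)\subset S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $b,c\in\k^*$, we have
\[
\begin{pmatrix}1&(b-1)/c\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\c&1\end{pmatrix}
\begin{pmatrix}1&(b^{-1}-1)/c\\0&1\end{pmatrix}
=\begin{pmatrix}b&0\\c&b^{-1}\end{pmatrix}.
\]
Apply \eqref{eq:ell} and let $c\to0$. In both cases, this shows that the diagonal matrices of $\SL_2(\k)$ fix $p$. Conjugation by these matrices multiplies the off-diagonal entry of an elementary matrix by an arbitrary square in $\k^*$. So any elementary matrix, with entries in $\k$ or in $K$ respectively, has conjugates under $S$ that tend to the identity. By \eqref{eq:ell} it fixes $p$, and elementary matrices generate $\SL_2$.
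\end{proof}

To prove the proposition, we rescale along a subvariety of codimension two. Rescaling at a point of $\p^n$ is the method of \cite{Bl10,BZ18}. The reason for codimension two is that such a subvariety cannot dominate the base of any ruling.

\begin{proof}[Proof of Proposition~\ref{prop:mautner}]
Write $K=L(y)$, so that $F=L(y,s)$ and $L$ has transcendence degree $n-2$. By Lemma~\ref{lem:SL2}(2), $S$ contains the maps $(y,s)\mapsto(y,s+ay)$ and $(y,s)\mapsto(y,b^2s)$ for $a\in\k$, $b\in\k^*$. The linear action of $\SL_2(\k)$ on $(y,s)$ is generated by translations of rulings, so it takes values in $G$, and then in $S$ by Lemma~\ref{lem:SL2}(1). It follows that $S$ contains the translations of $(y,s)$ by $\k^2$ and the homotheties
\[
h_b\colon(y,s)\mapsto(by,bs),\qquad b\in\k^*.
\]

Let $F=K'(s')$ be an arbitrary ruling. Since $S$ is closed, it suffices to show that $\PSL_2(K')\subset S$. Choose generators $x_1,\dots,x_N$ of $F$ consisting of $y$, $s$ and elements of $L$. Write $x_j=r_j(s')$, with $r_j$ a rational function over $K'$. For an indeterminate $t$, we have
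\[
r_j(s'+t)=x_j+t\,P_j(t)/Q_j(t),\qquad P_j,Q_j\in L[y,s][t],\quad Q_j(0)\neq0.
\]
Let $z_1,\dots,z_{n-1}$ be a transcendence basis of $K'$ over $\k$. As $\k$ is infinite, there is a point of $\k^2\subset\A^2(L)$ at which all $z_l$ are regular and none of the polynomials $Q_j(0)\in L[y,s]$ vanishes. The homotheties centred at this point also lie in $S$, so we may assume that it is the origin.

Let $\mathfrak n$ be the maximal ideal of the local ring $L[y,s]_{(y,s)}$. The residues of $z_1,\dots,z_{n-1}$ lie in $L$, so they are algebraically dependent over $\k$. Hence there is a non-zero element $\mu\in\k[z_1,\dots,z_{n-1}]\cap\mathfrak n$. Fix $a\in\k$ and put $g=T^{s'}_{a\mu^2}$. Substituting $t=a\mu^2$ above gives
\[
g^*x_j-x_j\in\mathfrak n^2.
\]
Set $e_j=1$ if $x_j\in\{y,s\}$ and $e_j=0$ otherwise. Then
\[
(h_b^{-1}gh_b)^*x_j=x_j+b^{-e_j}\,h_b^*(g^*x_j-x_j).
\]
The last term is a rational function of $b$, with coefficients in $F$, that vanishes at $b=0$. By Lemma~\ref{lem:limit}(1), $h_b^{-1}gh_b\to\id$ as $b\to0$. Thus $g\in S$ by \eqref{eq:ell}.

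As $a$ varies, these maps $g$ are the constant translations of the ruling $F=K'(s'/\mu^2)$. Lemma~\ref{lem:SL2}(2) gives $\PSL_2(K')\subset S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:T}}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
The action on the second factor of $Y\times\p^2$ gives a continuous homomorphism $\iota\colon\SL_3(\k)\to\Bir(X)$. Elementary matrices act as translations of rulings, so $\iota$ takes values in $G$. The group $\SL_3(\k)$ has property~(T) \cite[Theorem 1.4.15]{BHV08}, say with the pair $(Q,\varepsilon)$. A unitary representation of $G$ with an $(\iota(Q),\varepsilon)$-invariant unit vector therefore has a non-zero vector fixed by $\iota(\SL_3(\k))$. This group contains the constant translations of a ruling with base $Y\times\p^1$. By Proposition~\ref{prop:mautner}, the vector is fixed by $G$.
\end{proof}

In the same way, every fixed point theorem for continuous isometric actions of $\SL_3(\k)$ passes to the Cremona groups of rank at least two. The factor $\p^2$ cannot be replaced by $\p^1$:

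\begin{proposition}\label{prop:rankone}
Let $\k$ have characteristic zero, and let $X=Z\times\p^1$, where $Z$ is not geometrically uniruled. Then $\PSL_2(\k(Z))$ is dense in $\Bir(X)^+$, and $\Bir(X)^+$ does not have property~(T).
\end{proposition}

\begin{proof}
Put $K=\k(Z)$. The projection to $Z$ contracts the general fibre of any ruling $F=K'(s')$, so $K\subset K'$. These fields have the same transcendence degree and $K$ is algebraically closed in $F$, so they are equal. This gives the first claim. It also shows that $\Bir(X)^+$ lies in the closed subgroup $\PGL_2(K)$ of maps acting trivially on $K$.

Choose a finite extension $\k'$ over which $Z$ has a smooth point, and a probability measure $\nu$ on $Z(\k')$ that vanishes on proper subvarieties. The group $\PGL_2(\k')$ acts on a real hyperbolic space or on a tree, with a base point $o$. For $t>0$, the function $g\mapsto e^{-t\,d(go,o)}$ is of positive type \cite[Chapter 2 and Appendix C]{BHV08}. Hence so is
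\[
\varphi_t(g)=\int e^{-t\,d(g(z)o,o)}\,d\nu(z),\qquad g\in\PGL_2(K).
\]
This function is continuous by dominated convergence, because convergence of the parameters of a morphism implies convergence of $g(z)$ for almost every $z$. As $t$ decreases to $0$, $\varphi_t$ increases to $1$, uniformly on compact sets by Dini's theorem. Property~(T) would make the convergence uniform on $\Bir(X)^+$ \cite[Proposition 1.1.9]{BHV08}. But each $\varphi_t$ has infimum $0$ on $\PSL_2(\k)$.
\end{proof}

Uniruled complex curves and surfaces are ruled. So for a ruled complex variety $X$ of dimension at most three, $\Bir(X)^+$ has property~(T) if and only if $X$ is birational to a product $Y\times\p^2$.

\section{Divergent families of bounded degree}

From now on, $\k$ has characteristic zero. In this section we fix $(f_i)$ and $\omega$ as in Theorem~\ref{thm:contraction}, and use the notation of Section~\ref{sec:topology}. By Lemma~\ref{lem:limit}(2), the valuation $w=v\circ\sigma$ is different from $v$.

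\subsection{Existence of a ruling}

We use two facts about valuation rings of arbitrary rank. First, let $R_0\to C_0$ be an \'etale ring map, where $R_0$ is a valuation ring. Then the localisation of $C_0$ at a prime above the maximal ideal is a valuation ring \cite[Tag 0ASJ]{Stacks}. Second, let a valuation on a field $E(t)$ have residue field $\kappa_0$, and let its restriction to $E$ have residue field $\kappa_1$. If $\kappa_0$ is not algebraic over $\kappa_1$, then $\kappa_0=\kappa_1'(s)$ with $\kappa_1'$ finite over $\kappa_1$ and $s$ transcendental. This is Ohm's ruled residue theorem \cite{Oh83}.

\begin{lemma}\label{lem:ruled}
The variety $X$ is ruled.
\end{lemma}

\begin{proof}
We may assume $X$ smooth. Let $R_w$ be the valuation ring of $w$. Its residue field $\kappa_w$ is $\k$-isomorphic to $F$, so it suffices to show that $\kappa_w$ is ruled.

The restriction of $w$ to $F$ is trivial on $\k$, and has a centre $z\in X$. Suppose that $z$ is the generic point. Then $R_w$ contains $\cO\otimes F$, and its maximal ideal contains the maximal ideal $\mathfrak m\otimes F$. So $R_w$ dominates $R$, hence equals $R$, and $w=v$ by \eqref{eq:R}. This contradiction shows that $z$ has codimension $r\geq1$.

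Choose regular parameters $t_1,\dots,t_r$ of $\cO_{X,z}$, and lifts $t_{r+1},\dots,t_n$ of a transcendence basis of $\k(z)$. They define an \'etale map from an affine neighbourhood $\Spec C$ of $z$ to $\A^n$. Let $R_0=R_w\cap\k_\omega(t_1,\dots,t_n)$, with residue field $\kappa_0$. The ring
\[
C_0=C\otimes_{\k[t_1,\dots,t_n]}R_0
\]
is \'etale over $R_0$, and is a subring of $R_w$ with fraction field $F_\omega$. Its localisation at the centre of $w$ is a valuation ring dominated by $R_w$, and is thus equal to $R_w$. Therefore $\kappa_w$ is finite over $\kappa_0$, and is generated by $\kappa_0$ and $\k(z)$.

In particular, $\kappa_0$ has transcendence degree $n$ over $\k$. The residue field $\kappa_1$ of $w$ on $\k_\omega(t_2,\dots,t_n)$ has transcendence degree at most $n-1$. By Ohm's theorem, $\kappa_0=\kappa_1'(s)$ with $\kappa_1'$ finite over $\kappa_1$. Since $r\geq1$, the field $\kappa_1$ contains the residues of $t_{r+1},\dots,t_n$, so the elements of $\k(z)$ are algebraic over $\kappa_1$. Thus $\kappa_w=\big(\kappa_1'\cdot\k(z)\big)(s)$, with $s$ transcendental over $\kappa_1'\cdot\k(z)$.
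\end{proof}

\subsection{Rescaling the translations}

Fix generators $x_1,\dots,x_N$ of $F$. For a non-zero $\k_\omega$-derivation $D$ of $F_\omega$, put $v(D)=\min_jv(Dx_j)$. If $v(D)=0$, then \eqref{eq:R} shows that $D$ preserves $R$ and its maximal ideal $\mathfrak mR$. So it induces a non-zero $\k$-derivation $\bar D$ of $F$. Multiplying by elements of $\k_\omega^*$, we get in general
\begin{equation}\label{eq:D}
v(D\phi)\geq v(D)+v(\phi).
\end{equation}

Choose a ruling $F=K(y)$. Replacing $y$ by $1/y$ if necessary, we assume that $v(\sigma y)\geq0$. Let $\partial$ be the derivation $\partial/\partial y$ of $F_\omega=K_\omega(y)$.

\begin{lemma}\label{lem:scale}
There is $\lambda\in K_\omega^*$ such that $v(\lambda)>0$ and $v\big(\sigma\circ(\lambda\partial)\circ\sigma^{-1}\big)=0$.
\end{lemma}

\begin{proof}
Let $D_0=\sigma\partial\sigma^{-1}$. We need $v(\lambda)>0$ and $w(\lambda)=-v(D_0)$. Since $D_0(\sigma y)=1$, inequality \eqref{eq:D} gives $v(D_0)\leq0$. If $v(D_0)<0$, we can take $\lambda\in\k_\omega^*$.

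Suppose that $v(D_0)=0$ and that no such $\lambda$ exists. If $\lambda\in K_\omega^*$ has $w(\lambda)=0$, then $v(\lambda)\leq0$ and $v(\lambda^{-1})\leq0$, so $v(\lambda)=0$. Multiplying by constants, we see that $w=v$ on $K_\omega$.

The derivation $\bar D_0$ vanishes on the residue field of $\sigma(K_\omega)$ and sends the residue of $\sigma y$ to $1$. As the characteristic is zero, this residue is transcendental over that field. Likewise, $y$ is transcendental over the residue field $K$ of $K_\omega$. For $\lambda_j\in K_\omega$ we obtain
\[
w\Big(\sum\lambda_jy^j\Big)=\min_jw(\lambda_j)=\min_jv(\lambda_j)=v\Big(\sum\lambda_jy^j\Big).
\]
So $w=v$, a contradiction.
\end{proof}

The next lemma is known, see \cite[Section 1]{DL14}, where the argument is attributed to Koshevoi. We include a short proof.

\begin{lemma}\label{lem:slice}
Let $\delta\neq0$ be a $\k$-derivation of $F$ such that the power series $\exp(t\delta)\phi$ lies in $F(t)$ for every $\phi\in F$. Then $\delta=\partial/\partial s$ for some ruling $F=K'(s)$.
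\end{lemma}

\begin{proof}
Let $\delta$ act coefficientwise on power series in $t$. The derivation $\Delta=\partial_t-\delta$ annihilates $\exp(t\delta)\phi$. Write this series as $P/Q$, with $P,Q\in F[t]$ coprime and $Q$ monic. Then $Q$ divides $\Delta Q$, which has smaller degree. Hence $\Delta Q=\Delta P=0$.

If $\delta\phi\neq0$, one of $P,Q$ has the form $b_0t^r+b_1t^{r-1}+\cdots$ with $r\geq1$ and $b_0\neq0$. We get $\delta b_0=0$ and $\delta b_1=rb_0$, so $s=b_1/(rb_0)$ satisfies $\delta s=1$. In particular, $s$ is transcendental over $K'=\ker\delta$. The kernel of $\Delta$ on $F[t]$ is $K'[t+s]$. For arbitrary $\phi$ it follows that $\phi=P(0)/Q(0)\in K'(s)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:contraction}}

\begin{proof}[Proof of Theorem~\ref{thm:contraction}]
Take $\lambda$ from Lemma~\ref{lem:scale}, represent it by a bounded family $(\lambda_i)$ in $K$, and put $D=\sigma\circ(\lambda\partial)\circ\sigma^{-1}$. Since $v(\lambda)>0$, Lemma~\ref{lem:limit}(1), applied to $y$ and to generators of $K$, gives $\lim_\omega T^y_{a\lambda_i}=\id$ for all $a\in\k$.

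Let $\phi\in R$, and write $\sigma^{-1}\phi=r(y)$ with $r$ a rational function over $K_\omega$. Extend $\sigma$ to $F_\omega(t)$ by $\sigma t=t$. Since $\partial\lambda=0$, Taylor's formula gives
\[
E_\phi(t):=\sigma\big(r(y+t\lambda)\big)=\sum_{m\geq0}\frac{t^m}{m!}D^m\phi\ \in\ F_\omega(t)\cap R[[t]].
\]
Write $E_\phi=P/Q$ with $P,Q\in F_\omega[t]$, normalised so that $Q\in R[t]$ and $\bar Q\neq0$. Then $P=QE_\phi$ lies in $R[t]$, and reduction gives
\[
\bar P=\bar Q\cdot\exp(t\bar D)\bar\phi.
\]
Every element of $F$ is a residue $\bar\phi$, so Lemma~\ref{lem:slice} applies to $\bar D$. Thus $\bar D=\partial/\partial s$ for a ruling $F=K'(s)$.

For $a\in\k$, the family $f_i^{-1}\circ T^y_{a\lambda_i}\circ f_i$ has bounded degree, and the automorphism of $F_\omega$ that it induces sends $\phi$ to $E_\phi(a)$. If $\bar Q(a)\neq0$, then $E_\phi(a)=P(a)/Q(a)$ lies in $R$ and has residue $\bar P(a)/\bar Q(a)=(T^s_a)^*\bar\phi$. Taking $\phi=x_1,\dots,x_N$ excludes only finitely many $a$. For the others, Lemma~\ref{lem:limit}(1) gives the second limit.
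\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
If $X$ is not ruled, then every ultrafilter on a set of bounded degree converges, by Theorem~\ref{thm:contraction}.

Conversely, let $F=K(s)$ be a ruling. The subgroup $\PSL_2(\k)\subset\PSL_2(K)$ has bounded degree. Its elements $h_b\colon s\mapsto b^2s$ satisfy $h_b^{-1}T^s_{b^2}h_b=T^s_1$. If they had a cluster point in $\Bir(X)$ as $b\to0$, we would get $T^s_1=\id$. So $\PSL_2(\k)$ is not relatively compact.
\end{proof}

\section{Unitary representations and continuous homomorphisms}

The following example shows that Theorems~\ref{thm:HM} and~\ref{thm:closed} need the bound on the degree.

\begin{example}
Consider the maps $f_m\colon(x,y)\mapsto(x+y^m/m!,y)$ of $\C^2$ from \cite[Example 3.3]{BeZ21}. They leave every compact subset of $\Bir(\p^2_\C)$, since compact sets have bounded degree. They converge locally uniformly to the identity, so $\kappa(f_m)$ tends strongly to the identity, where $\kappa$ is the representation of Example~\ref{ex:densities}. Yet $\kappa$ is faithful, and no non-zero square-integrable half-density is invariant under the translations of a ruling.
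\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:HM}]
If $\PSL_2(K)$ fixes a unit vector $\xi$, then $\langle\pi(f)\xi,\xi\rangle=1$ on $\PSL_2(\k)$. We have just seen that this group has bounded degree and is not relatively compact. So (1) implies (2).

Suppose that (1) fails. Then there are vectors $\xi,\eta$, a number $\varepsilon>0$, and $(f_i)$ and $\omega$ as in Theorem~\ref{thm:contraction}, with $|\langle\pi(f_i)\xi,\eta\rangle|\geq\varepsilon$ for all $i$. Let $\zeta$ be the weak limit of $\pi(f_i^{-1})\eta$ along $\omega$. Then $|\langle\xi,\zeta\rangle|\geq\varepsilon$, so $\zeta\neq0$.

Take $a$ outside the finite exceptional set of Theorem~\ref{thm:contraction}, and put $g_i=f_i^{-1}T^y_{a\lambda_i}f_i$. We have
\[
\pi(g_i)\,\pi(f_i^{-1})\eta=\pi(f_i^{-1})\,\pi(T^y_{a\lambda_i})\eta.
\]
The right-hand side tends weakly to $\zeta$, because $\pi(T^y_{a\lambda_i})\eta\to\eta$ in norm. The left-hand side tends weakly to $\pi(T^s_a)\zeta$, because $\pi(g_i)^*\to\pi(T^s_a)^*$ strongly. So $T^s_a$ fixes $\zeta$ for all but finitely many $a\in\k$, and hence for all $a$. By Lemma~\ref{lem:SL2}(2), $\PSL_2(K')$ fixes $\zeta$, and (2) fails.
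\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HM}]
(1) By Theorem~\ref{thm:HM}, it suffices to show that a vector fixed by $\PSL_2(\k(Z))$, where $Z$ is the base of a ruling, is fixed by $\Bir(X)^+$. This holds if $Z$ is ruled, by Proposition~\ref{prop:mautner}. It also holds if $Z$ is not geometrically uniruled, by Proposition~\ref{prop:rankone}. These two cases cover all complex $Z$ of dimension at most two.

If $X=\p^2_\k$, then $Z$ is rational by L\"uroth's theorem. If $X=\p^3_\R$, take $Z$ smooth and projective. It is geometrically rational by Castelnuovo's theorem. The number of connected components of the real locus is a birational invariant of smooth projective varieties, so $Z(\R)$ is non-empty and connected. By Comessatti's theorem \cite[Chapter VI]{Si89}, such a surface is rational over $\R$.

(2) A ruling of $X'$ with base $Z$ gives a ruling of $X$ with the ruled base $Z\times\p^1$ and the same constant translations. By Proposition~\ref{prop:mautner}, these fix no non-zero vector. Apply Theorem~\ref{thm:HM} to $X'$.
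\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $(f_i)$ be a family in $B$ such that $\rho(f_i)$ converges to some $h$ along an ultrafilter $\omega$. If $(f_i)$ did not converge along $\omega$, then Theorem~\ref{thm:contraction} would give $a\neq0$ with
\[
\rho(T^s_a)=\lim_\omega\rho(f_i)^{-1}\rho(T^y_{a\lambda_i})\rho(f_i)=h^{-1}h=1,
\]
contradicting injectivity. So $(f_i)$ converges, and its limit is the unique element $f$ with $\rho(f)=h$. Both claims follow.
\end{proof}

For instance, a sequence $(f_m)$ of bounded degree converges in $\Bir(X)$ if and only if $\kappa(f_m)$ converges strongly to a unitary operator.

\begin{question}\label{q:cancel}
If $Z\times\p^1$ is birational to $\p^n_\k$ with $n\geq2$, is $Z$ ruled?
\end{question}

A positive answer would extend Corollary~\ref{cor:HM}(1) to $\p^n_\k$, with the same proof. We know of no counterexample. Some smooth complex cubic threefolds are stably rational \cite{TZ26}, but their product with $\p^1$ is never rational \cite{GX26}. A non-ruled base does not force the ruling to be unique, contrary to a statement in \cite[Section 3.1]{DL14}: if $C$ is a conic without rational point, both projections of $C\times C$ are rulings with base $C$.

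\section{An obstruction to Lie group structures}

Let $\k=\R$ or $\k=\C$, $n\geq2$ and $G=\Bir(\p^n_\k)$. We use two facts about a Lie group modelled on a Hausdorff locally convex space \cite[Section II]{Ne06}. Its adjoint action is continuous. If it is connected, a smooth automorphism is determined by its derivative at the identity.

\begin{proof}[Proof of Proposition~\ref{prop:Lie}]
Suppose that $G$ is such a Lie group, with Lie algebra $E$.

We first show that compact subsets of $E$ span finite-dimensional subspaces. Otherwise there is a bounded sequence of independent vectors $e_j$. Let $\Sigma_m$ be the simplex with vertices $e_1/m,\dots,e_m/m$. By local convexity, $\{0\}\cup\bigcup_{m\geq m_0}\Sigma_m$ is compact, and it lies in a chart for large $m_0$. Compact subsets of $G$ have bounded degree \cite[Lemma 5.13]{BF13}, so some $\Bir(\p^n_\k)_{\leq d}$ contains topological simplices of arbitrarily large dimension. In each of them, the maps of the largest degree $d'\leq d$ form a non-empty open set. But the maps of degree exactly $d'$ embed, by their coefficients, in a finite-dimensional projective space. This contradicts invariance of domain.

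Fix $e\in E$. Let $H\to G$ be a continuous homomorphism from a connected finite-dimensional Lie group. Choose a compact neighbourhood $W$ of $1\in H$ for which the span of $\Ad(W)e$ has minimal dimension. This span is preserved by any neighbourhood $W'$ with $W'W'\subset W$. So $e$ lies in a finite-dimensional representation of $H$.

Take affine coordinates $(x,s,\dots)$, and write $T_\lambda=T^s_\lambda$ for $\lambda\in\R(x)$. Each one-parameter group $t\mapsto T_{t\lambda}$ is the image of the upper unipotent subgroup under a homomorphism $\SL_2(\R)\to G$. So $\Ad(T_{t\lambda})e=\exp(tN_\lambda)e$, where $N_\lambda$ is nilpotent on a finite-dimensional space. This is a polynomial in $t$, whose degree is less than the dimension of the span of its values on $[0,1]$. Taking $H=\R^2$ shows that $\lambda\mapsto N_\lambda e$ is $\R$-linear.

Let $\lambda$ vary in a family over a compact parameter space, with numerator and non-zero denominator of bounded degree and continuous coefficients. The vectors $\Ad(T_{t\lambda})e$, $t\in[0,1]$, then form a compact set. So the degrees of these polynomials in $t$ are bounded, and Lagrange interpolation shows that $N_\lambda e$ varies continuously.

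Compose $\lambda\mapsto N_\lambda e$ with a continuous linear form on $E$, and extend the result to a $\C$-linear map $\theta\colon\C(x)\to\C$. Taking real and imaginary parts, we see that
\[
u(a)=\theta\Big(\frac1{x-a}\Big),\qquad\theta\Big(\frac1{(x-a)(x-b)}\Big),\qquad\theta\Big(\frac1{1-cx}\Big)
\]
are continuous functions of $a,b,c\in\C$. The second is the difference quotient of $u$, so $u$ is entire. The third shows that $-a\,u(a)\to\theta(1)$ as $a\to\infty$. By Liouville's theorem $u=0$, and hence $\theta(1)=0$.

This holds for all continuous linear forms and all $e$, so $\Ad(T_1)$ is the identity. As $G$ is topologically simple \cite[Theorem 2]{BZ18}, $\Ad$ is trivial. For the same reason $G$ is connected, its identity component being non-trivial. So all inner automorphisms of $G$ are trivial, which is absurd.
\end{proof}

\end{document}
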